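\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\cas}{cas}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The resolution problem]{Representation theory and the resolution problem in three-dimensional cryo-electron microscopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many noisy projection images, taken in unknown uniformly random orientations, are needed to reconstruct a molecule to a given resolution in cryo-electron microscopy (cryo-EM). The molecule is not band limited. It is drawn from a Gaussian random atom model of Sobolev smoothness $s>0$. For noise level $\sigma$ bounded below, we prove that reaching spatial frequency $K$ takes $\sigma^{6}K^{4s+8}$ images, up to powers of $\log K$. The exponent of $K$ is twice the one for tomography with known orientations. No estimator does better, and a polynomial time algorithm based on three moments attains the bound. The algorithm rests on an operator of representation theoretic origin, called the marching operator, which carries the signal from one degree of spherical harmonics to the next while dissipating the noise. As a consequence, images can be classified by viewing direction asymptotically as well as if the molecule were known.
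\end{abstract}

\maketitle

\section{Introduction}

Cryo-EM reconstructs a molecule in three dimensions from two-dimensional images of many frozen copies of it. Every copy lies in its own orientation, which is not recorded. Every image is dominated by noise, because the specimen tolerates only a small dose of electrons. The remedy is to combine many images, and a basic question of the subject is how many are needed in order to see details of a given size; see the survey \cite{BBS}. We answer this question, up to logarithms, in the following model.

\subsection{Mathematical model}

Let $X$ be the manifold of oriented orthonormal frames $x=(e_1,e_2,e_3)$ in $\R^3$, and let $\pi(x)=e_3$ be the viewing direction. Fix $s>0$.

\begin{itemize}
\item The molecule is the potential of random charges in the unit ball $\Ball$:
\[
\phi=\kappa*(1_{\Ball}\cW).
\]
Here $\cW$ is Gaussian white noise on $\R^3$, and $\kappa$ is a known integrable radial function whose Fourier transform $a(|\xi|)$ satisfies
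\[
a(r)\asymp(1+r)^{-s-3/2}.
\]
This is a Gaussian form of Wilson's random atom model \cite{Si,GS}. The molecule has Sobolev smoothness of every order below $s$. The screened Coulomb potential corresponds to $s=1/2$.

\item The clean image in the frame $x$ is
\[
I_x(\phi)(u)=\int_{\R}\phi(u_1e_1+u_2e_2+te_3)\,dt,\qquad u\in\R^2.
\]

\item The data are $Y_i=I_{x_i}(\phi)+\sigma Z_i$ for $i=1,\dots,N$. The frames $x_i$ are Haar distributed and unobserved, the $Z_i$ are white noises on $\R^2$, and all of these are independent. The noise level $\sigma$ is known.
\end{itemize}

Rotating or reflecting $\phi$ does not change the law of the data. We therefore measure errors by
\[
\dist(\psi,\phi)=\min_{g\in O(3)}\|g\psi-\phi\|_{L^2(\R^3)},\qquad
\dist_*(\psi,\phi)=\min_{g\in O(3)}\|g\psi-\phi\|_*,
\]
where $\|\phi\|_*^2=\int_X\|I_x(\phi)\|^2_{L^2}\,dx$. The first distance is the error in the molecule. The second is the root mean square error in its clean images.

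\subsection{Class averaging and resolution}

Class averaging estimates clean images by aligning and averaging images of similar viewing directions. Hadani and Singer \cite{HS} justified the classification algorithm of \cite{SZSH} by computing the spectrum of the localized parallel transport operator. Their analysis takes as given that alignments of neighboring images approximate parallel transport on the sphere. It leaves open how well the clean images, and the molecule, can be recovered from the noisy images themselves.

With known frames there is a classical count \cite{RH}. The signal power at frequency $K$ is $K^{-2s-3}$, and a unit cell at that frequency is met by a fraction $1/K$ of the images. Thus about $\sigma^2K^{2s+4}$ images resolve frequency $K$, which gives an error of order $K^{-s}$.

With unknown frames, the existing theory mostly fixes a finite dimensional space of molecules and lets $\sigma\to\infty$. Following Kam \cite{K}, it relates estimation to moments. The third moment, at a cost of order $\sigma^6$, determines a generic molecule up to finitely many choices \cite{BB,FL}, and up to $O(3)$ under conditions on the radial shells; see \cite{Ba} and the earlier work cited there. These results do not give the dependence on the resolution. For rotations \emph{without} projection, Liu and Moitra \cite{LM} obtained a bound which is quasi-polynomial in the band limit. Sharp dependence on the dimension has been obtained for shifts of a band limited or discrete signal on the circle \cite{DFZ,RBO}.

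\medskip
\textbf{To summarize:} the problem is to find the number of images as a function of both $\sigma$ and $K$, and to attain it efficiently.

\subsection{Main results}

Fix $\sigma_0>0$ and put
\[
n=N/\sigma^6.
\]
All limits are taken as $n\to\infty$. The noise level $\sigma\ge\sigma_0$ may stay fixed or vary arbitrarily.

\begin{theorem}\label{upper_thm}
Let $\varepsilon=(n^{-1}\log^{14}n)^{1/(4s+8)}$. There is a randomized estimator $\widehat\phi$, computable in time polynomial in $N$, with the following property. For almost every molecule $\phi$, with probability tending to one,
\[
\dist(\widehat\phi,\phi)\le\varepsilon^{s}\quad\text{and}\quad\dist_*(\widehat\phi,\phi)\le\varepsilon^{s+1/2}.
\]
\end{theorem}

\begin{theorem}\label{lower_thm}
Let $\varepsilon=(n\log^2n)^{-1/(4s+8)}$. For every estimator $\widehat\phi$, the probability, over the molecule and the data, that
\[
\dist(\widehat\phi,\phi)\le\varepsilon^{s}\quad\text{or}\quad\dist_*(\widehat\phi,\phi)\le\varepsilon^{s+1/2}
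\]
tends to zero.
\end{theorem}

Running time counts linear measurements of the images, standard operations of real linear algebra and Gaussian random draws. Up to logarithms, the two theorems say that resolution $K=1/\varepsilon$ takes
\[
N\approx\sigma^6K^{4s+8}
\]
images. At a fixed noise level, this is the \emph{square} of the count for known frames.

By the Cameron--Martin theorem, both statements remain true for the molecule $\kappa*(1_\Ball(f+\delta\cW))$, for any fixed $f\in L^2(\Ball)$ and $\delta>0$. Hence they cover an arbitrarily small random perturbation of any square integrable charge distribution.

Theorem \ref{upper_thm} also settles the classification problem in this model. Consider two further images $Y,Y'$ with frames $x,x'$. Let $\nu_\psi$ be the conditional law of the inner product $(\pi(x),\pi(x'))$ given $Y,Y'$, computed as if the molecule were $\psi$. An observer who knows $\phi$ decides optimally whether the two images are neighbors by using $\nu_\phi$.

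\begin{proposition}\label{class_prop}
For every $\psi$, the expected total variation distance between $\nu_\psi$ and $\nu_\phi$ is at most $\sqrt2\,\dist_*(\psi,\phi)/\sigma$. In particular, it tends to zero in probability for $\psi=\widehat\phi$.
\end{proposition}

For a proof, see Appendix \ref{proofs_sec}.

The model has the idealizations of \cite{HS}: uniform orientations, centered images and no contrast transfer function. The power law for $a$ is essential to our proofs. The constants are very large, and the algorithm is not proposed for practical use.

\subsection{Correlation data}

To work over the real numbers we use the Hartley transform
\[
F(\xi)=\int\phi(v)\cas(v\cdot\xi)\,dv=a(|\xi|)\int_\Ball\cas(v\cdot\xi)\,d\cW(v),\qquad\cas=\cos+\sin.
\]
For $\omega$ in the unit sphere $\Sph$, we write $F[\omega]$ for the function $r\mapsto F(r\omega)$, regarded as a vector in the radial space $\cR=L^2(\R_+,r\,dr/2\pi)$. The molecule is encoded by the operator
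\[
A:L^2(\Sph)\to\cR,\qquad Ay=\int_\Sph F[\omega]\,y(\omega)\,d\omega.
\]
Let $V_l$ be the space of real spherical harmonics of degree $l$, let $\Pi_l$ be the orthogonal projection onto it, and put $A_l=A|V_l$. Let $M_k$ be multiplication on $\Sph$ by the homogeneous polynomial
\[
p_k(\xi)=\int_\Ball(v\cdot\xi)^k\,d\cW(v).
\]
The \emph{correlation data} consist of the vector $A1$ and the operators
\[
G_l=A\Pi_lA^*,\qquad T_{k,l}=AM_k\Pi_lA^*\qquad(l\ge0,\ 2\le k\le13).
\]
They are unchanged when $\phi$ is rotated or reflected.

Kam \cite{K} observed that the second moment of the images gives $G_l$, and hence gives each $A_l$ up to an orthogonal transformation of $V_l$. The third moment is harder to use, since it sees only coplanar triples of frequencies. However, the restriction of $p_k$ to the image plane is a linear function of the image. Applying Kam's argument to the pair $p_kF,F$ therefore extracts $T_{k,l}$ from the third moment.

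\subsection{The marching algorithm}

The algorithm is a form of frequency marching \cite{BG,BB,LM}. It has four steps.

\medskip
\textbf{Step 1 (Correlation data):} estimate the correlation data up to frequency of order $K$. Add artificial noise so that the errors become independent and Gaussian.

\textbf{Step 2 (Coordinates):} from the data of low degree, express the three coordinate functions on $\Sph$ as polynomials in $p_2,\dots,p_{13}$.

\textbf{Step 3 (Transfer matrices):} substitute the correlation data into these polynomials. This gives nearly unbiased estimates of matrices which turn $A_l$ into $A_{l+1}$.

\textbf{Step 4 (Marching):} starting from $A_0$, apply these matrices $K$ times.

\medskip
At the optimal sample size, the transfer matrices of high degree are known only to a relative accuracy which is an inverse power of $\log K$. A deterministic stability bound over $K$ steps is then useless. We show instead that noise introduced $t$ steps earlier retains a fraction $O(1/t)$ of its energy. The total loss is a harmonic sum.

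\subsection{Structure of the paper}

\begin{itemize}
\item Section \ref{prelim_sec} states the properties of a typical molecule, the dissipation property of the marching operator (Theorem \ref{march_thm}) and the algebraic identity behind the algorithm (Theorem \ref{alg_thm}).
\item Section \ref{upper_sec} specifies the algorithm and proves Theorem \ref{upper_thm}.
\item Section \ref{lower_sec} proves Theorem \ref{lower_thm} by harmonic analysis on $X$.
\item Appendix \ref{proofs_sec} contains the remaining proofs.
\end{itemize}

\section{Preliminaries and main results}\label{prelim_sec}

\subsection{Setup}

The invariant measures on the circle, the sphere and compact groups have total mass one. For operators, $\|\cdot\|$ is the operator norm, $\langle\cdot,\cdot\rangle$ is the Hilbert--Schmidt product, and $+$ denotes the Moore--Penrose inverse. Positive constants $c,C$ may depend on $s$, $a$ and $\sigma_0$, but never on $N$, $\sigma$ or a frequency.

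Put $x_\theta=\cos\theta\,e_1+\sin\theta\,e_2$. The planar Hartley transform identifies $L^2(\R^2)$ isometrically with $\cI=L^2(S^1;\cR)$. By the Fourier slice theorem, the clean image becomes $I_x(\theta)=F[x_\theta]$. Plancherel's theorem gives
\begin{equation}\label{norm_eq}
\|\phi\|_*^2=\int_\Sph\|F[\omega]\|^2d\omega=\sum_l\|A_l\|_\HS^2,\qquad
\|\phi\|_{L^2}^2=\frac1\pi\int_\Sph\|\sqrt r\,F[\omega]\|^2d\omega.
\end{equation}

\subsection{Regular molecules}

Fix the odd integer $d=2179$, and write
\[
\lambda_l=(1+l)^{-2s-3},\qquad W_l=\bigoplus_{j\ge0,\ |j-l|\le d}V_j.
\]
For $J=1,2,4,\dots$, let $I_x^{[J]}$ be the image of the part of $\phi$ with degrees $J\le l<2J$, and put
\[
z_J(\phi)=J^{1/4}\sup_x\|I_x^{[J]}\|.
\]

\begin{proposition}\label{reg_prop}
There is an absolute positive integer $b$ such that almost every molecule satisfies the following conditions, for some finite $\Gamma=\Gamma(\phi)$.
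\begin{itemize}
\item[(R1)] $\|A_l\|^2\le\Gamma\lambda_l$ for all $l$.
\item[(R2)] $\|1_{r\le b(1+l)}Ay\|^2\ge\Gamma^{-1}\lambda_l\|y\|^2$ for all $l$ and all $y\in W_l$.
\item[(R3)] $\sup_\Sph|p_k|\le\Gamma(k+1)^2$ for all $k$, and $\int_{|\xi|\ge R}F^2\le\Gamma R^{-2s}$ for all $R\ge1$.
\item[(R4)] The products $p_2^{\alpha_2}\cdots p_{13}^{\alpha_{13}}$ with $\sum k\alpha_k=d$ span the homogeneous polynomials of degree $d$ on $\R^3$.
\item[(R5)] $\sum_Jz_J(\phi)\le\Gamma$.
\end{itemize}
Moreover, $\E\exp(tz_J^2)\to1$ as $J\to\infty$, for every fixed $t>0$.
\end{proposition}

For a proof, see Appendix \ref{proofs_sec}. We call such a molecule \emph{$\Gamma$-regular}.

We record two consequences. The reproducing kernel of $V_l$ has norm $\sqrt{2l+1}$, so (R1) and $s>0$ give
\begin{equation}\label{sup_eq}
\sup_x\|I_x\|\le\sum_l\sqrt{2l+1}\,\|A_l\|\le C\sqrt\Gamma.
\end{equation}
Next, $F/a=\sum_k\pm p_k/k!$. If $f_S$ is the sum of the terms with $k<S$, then (R3) gives
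\begin{equation}\label{taylor_eq}
\sup_{|\xi|\le S/4}|F/a-f_S|\le\Gamma\sum_{k\ge S}(k+1)^2(e/4)^k\le C\Gamma(3/4)^S.
\end{equation}

\subsection{The correlation data as moments}

Let $P_l$ be the Legendre polynomial, and put
\[
h_l(\theta)=\frac\pi2(2l+1)|\sin\theta|\,P_l(\cos\theta).
\]

\begin{proposition}\label{moment_prop}
The following statements hold.
\begin{enumerate}
\item For $2\le k\le13$ there is a trigonometric polynomial $\theta\mapsto\rho_{k,\theta}\in\cI$, depending only on $a$, such that $\langle I_x,\rho_{k,\theta}\rangle=p_k(x_\theta)$ for all $\theta$, for almost every $\phi$ and $x$.
\item We have
\[
T_{k,l}=\iiint h_l(\theta-\theta')\,p_k(x_\theta)\,F[x_\theta]\otimes F[x_{\theta'}]\,d\theta\,d\theta'\,dx.
\]
Omitting $p_k$ gives $G_l$. These formulas hold for any continuous function $\Sph\to\cR$ in place of $F$, with $A$ defined accordingly.
\item For vectors $C_0,\dots,C_m$ in a Hilbert space,
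\[
\int\Big\|\sum_{l\le m}h_l(\theta)C_l\Big\|^2d\theta\le\frac\pi2(2m+1)\sum_{l\le m}\|C_l\|^2.
\]
\end{enumerate}
\end{proposition}

For a proof, see Appendix \ref{proofs_sec}.

\subsection{The marching operator}

For $i=1,2,3$ define $E_{l,i}:V_l\to V_{l+1}$ by
\[
E_{l,i}\,y=\gamma_l\,\Pi_{l+1}(\omega_iy),\qquad\gamma_l^2=\frac{2l+3}{l+1}.
\]
The kernel of $\Pi_l$ is $(2l+1)P_l(\omega\cdot\omega')$. Hence the recurrence $(2l+1)tP_l=(l+1)P_{l+1}+lP_{l-1}$ gives
\begin{equation}\label{unit_eq}
\sum_iE_{l,i}E_{l,i}^*=\Id.
\end{equation}
The \emph{marching operator} is
\[
\Phi_l:\mathrm{End}(V_l)\to\mathrm{End}(V_{l+1}),\qquad\Phi_l(M)=\sum_iE_{l,i}ME_{l,i}^*.
\]
For $j\le l$, put $\Phi_{l,j}=\Phi_{l-1}\circ\dots\circ\Phi_j$, with $\Phi_{l,l}$ the identity.

We say that a random matrix $M$ has \emph{variance at most $v$} if $\Var\langle M,H\rangle\le v\|H\|_\HS^2$ for every deterministic $H$. We also use the norm
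\[
\tn M=\sup_{\|y\|=1}\big(\E\|My\|^2\big)^{1/2}=\|\E M^*M\|^{1/2}.
\]

\begin{theorem}[Dissipation]\label{march_thm}
Every random $M\in\mathrm{End}(V_j)$ satisfies $\tn{\Phi_{l,j}(M)}\le\tn M$. If $M$ has mean zero and variance at most $v$, then
\[
\tn{\Phi_{l,j}(M)}^2\le\frac{2l+1}{2(l-j)+1}\,v.
\]
\end{theorem}

For a proof, see Appendix \ref{proofs_sec}. The mechanism resembles the averaging of unbiased products over many paths in synchronization on grids \cite{AM}.

\subsection{Main algebraic structure}

Let $\mathcal Q$ be the span of the monomials $t_2^{\alpha_2}\cdots t_{13}^{\alpha_{13}}$ with $\sum k\alpha_k=d$, with these monomials as an orthonormal basis. Matrices are substituted into a monomial in the displayed order. On the sphere, $\omega_i$ agrees with the form $\xi_i|\xi|^{d-1}$. Thus (R4) provides $q_1,q_2,q_3\in\mathcal Q$ with
\begin{equation}\label{q_eq}
q_i(p_2,\dots,p_{13})=\omega_i\quad\text{on }\Sph.
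\end{equation}

Fix $l$, and sum the correlation data over the degrees which occur in $W_l$:
\[
G=\sum_{|j-l|\le d}G_j,\qquad T_k=\sum_{|j-l|\le d}T_{k,j}.
\]
Write $A_W=A|W_l$. Put $U_k=T_kG^+$, and define the \emph{transfer matrices}
\begin{equation}\label{B_eq}
B_{l,i}=\gamma_l\,(G_{l+1}G^+)\;q_i(U_2,\dots,U_{13})\;(G_lG^+).
\end{equation}

\begin{theorem}\label{alg_thm}
Suppose that $A_W$ is injective. Then $q(U)Ay=A(q(p)y)$ for all $q\in\mathcal Q$ and $y\in V_l$. The operator $A_l^\flat=\Pi_lA_W^+$ is a left inverse of $A_l$, and
\[
B_{l,i}=A_{l+1}E_{l,i}A_l^\flat,\qquad A_{l+1}=\sum_iB_{l,i}A_lE_{l,i}^*.
\]
\end{theorem}

For a proof, see Appendix \ref{proofs_sec}.

\section{Analysis of the marching algorithm}\label{upper_sec}

In this section we fix a regular molecule which satisfies Proposition \ref{moment_prop}(1). Constants may depend on it, and $n$ is large. The algorithm itself does not use these constants.

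\subsection{Two lemmas}

\begin{lemma}\label{gauss_lem}
Let $\eta_1,\dots,\eta_N\in\R^D$, $N\ge3$, be independent and identically distributed with mean $\mu$. Suppose that $\E\langle\eta_1-\mu,u\rangle^4\le\beta^4$ for all unit vectors $u$. From the sample and $\beta$ one can compute, in randomized polynomial time, a vector whose law is within total variation distance $CD/\sqrt N$ of $\mathcal N(\mu,2\beta^2\lfloor N/3\rfloor^{-1}\Id)$. The constant is absolute.
\end{lemma}

\begin{lemma}\label{prod_lem}
Let $H_1,\dots,H_m$ be independent random $S\times S$ matrices with $\|\E H_j\|\le1$ and variance at most $v$. If $mSv\le1$, then $H_1\cdots H_m$ has variance at most $emv$.
\end{lemma}

Both are proved in Appendix \ref{proofs_sec}.

\subsection{Set-up}

Put
\[
L=\lceil\log n\rceil,\qquad K=\big\lfloor(n/L^{13})^{1/(4s+8)}\big\rfloor,\qquad R=2bK,\qquad S=4R.
\]
Let $\cR_K\subset\cR$ consist of the functions $1_{r\le R}\,a(r)f(r)$, where $f$ is a polynomial of degree less than $S$. It has dimension $S$. Let $\cI_K\subset\cI$ consist of the trigonometric polynomials of degree less than $S$ with values in $\cR_K$.

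The truncated transform $F^K=1_{r\le R}\,af_S$ has all its slices in $\cI_K$. By (\ref{taylor_eq}), they differ by $O(e^{-cK})$ from the orthogonal projections of the clean images onto $\cI_K$.

For the rest of this section, $A$ and the correlation data refer to $F^K$, while the $p_k$ remain those of $\phi$. Thus $G_l$ and $T_{k,l}$ are $S\times S$ matrices. By (R1), (R2) and (\ref{taylor_eq}), $A$ is injective on $W_l$ for $l\le K$, and
\begin{equation}\label{cond_eq}
\|A_l\|\le C\lambda_l^{1/2}\quad(l\le2K),\qquad\|(A|W_l)^+\|\le C\lambda_l^{-1/2}\quad(l\le K).
\end{equation}

\subsection{Estimation of the correlation data}

The correlation data with $l\le K+d$ form a vector $\mu\in\R^D$, where $D=O(K^3)$. For an image $Y$ and $j\le3$, consider the Wick power
\[
Y^{\diamond j}=\E_{Z'}(Y+\sqrt{-1}\,\sigma Z')^{\otimes j},
\]
where $Z'$ is an independent white noise. Its conditional mean given $x$ is $I_x^{\otimes j}$.

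Insert these powers into the formulas of Proposition \ref{moment_prop}(2). That is, replace $p_k(x_\theta)$ by pairing with $\rho_{k,\theta}$, and project the other two factors onto $\cI_K$. For $A1$, use the average over $\theta$ of the projected image. This defines a statistic $\eta(Y)\in\R^D$, which uses $O(K^2)$ linear measurements of $Y$.

By Proposition \ref{moment_prop}(3), for every unit vector $u\in\R^D$,
\[
\langle\eta(Y),u\rangle=\sum_{j=1}^3\langle Y^{\diamond j},\Theta_j\rangle,\qquad\|\Theta_j\|\le C\sqrt K.
\]
In particular $\|\E\eta-\mu\|\le Ce^{-cK}$. Given $x$, expand $Y^{\diamond j}$ in Wick powers of the noise. The Wick isometry and (\ref{sup_eq}) bound the $L^2$ norm of $\langle\eta,u\rangle$ by $C\sigma^3\sqrt K$. For Gaussian polynomials of degree at most three, the $L^4$ norm is at most $3^{3/2}$ times the $L^2$ norm \cite{J}. So Lemma \ref{gauss_lem} applies with $\beta^2=\sigma^6KL$.

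Since $N\ge\sigma_0^6K^8$, the error $D/\sqrt N$ tends to zero. The output variance is $\tau_0^2=2\beta^2/\lfloor N/3\rfloor\asymp KL/n$. The bias is $o(\tau_0)$, so it also changes the law by $o(1)$ in total variation. We may therefore assume that the output has exactly the law $\mathcal N(\mu,\tau_0^2\Id)$.

Next we apply the standard device of Gaussian cloning. Put $m=(2d+1)dL^3+1$, and draw independent vectors $\zeta_1,\dots,\zeta_m$ of law $\mathcal N(0,m\tau_0^2\Id)$, with average $\bar\zeta$. Adding $\zeta_j-\bar\zeta$ to the output produces $m$ jointly Gaussian, uncorrelated vectors. We thus have $m$ independent \emph{copies} of the data, each of law $\mathcal N(\mu,\tau^2\Id)$, where
\begin{equation}\label{tau_eq}
\tau^2=m\tau_0^2\le\frac{CKL^4}n\le\frac{C\lambda_K^2}{KL^9}.
\end{equation}

\subsection{Computation of the coordinates}

This step uses one copy and a bounded number of its matrices. With probability tending to one, their errors in operator norm, and the error in $A1$, are at most $C\tau\sqrt S\le C\lambda_K$. Let $\widehat A_0$ be given by the estimate of $A1$.

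We use two standard perturbation bounds \cite{SS}. Suppose that a matrix has known rank, that its nonzero singular values lie in $[c,C]$, and that it is known within a small error $\delta$. Then the truncated singular value decomposition gives its pseudoinverse within $O(\delta)$. If the matrix is $HH^*$ with $H$ injective, it also gives $H$ within $O(\delta)$, up to an orthogonal factor on the right.

Factoring the estimate of $G_1$ gives $\widehat A_1$, within $C\lambda_K$ of $A_1O$ for some $O\in O(V_1)$. Every such $O$ is induced by an element of $O(3)$. Moving $\phi$ by this element changes neither $\mu$ nor our constants, so we may assume $O=\Id$.

Apply Theorem \ref{alg_thm} with $l=0$. The linear map
\[
\Xi:\mathcal Q\to\cR_K,\qquad\Xi(q)=q(U)A1=A(q(p)),
\]
has rank $(d+1)(d+2)/2$ by (R4). Its nonzero singular values lie in $[c,C]$ by (\ref{cond_eq}). The matrix $G$ has rank $(d+1)^2$, so the first expression lets us compute $\Xi$ within $C\lambda_K$. Since $A$ is injective on $W_0$, the polynomials $q_i=\Xi^+A_1\omega_i$ satisfy (\ref{q_eq}). We obtain estimates with
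\begin{equation}\label{init_eq}
\|\widehat q_i-q_i\|\le C\lambda_K,\qquad\|\widehat A_0-A_0\|\le C\lambda_K.
\end{equation}
From now on we condition on this copy and assume (\ref{init_eq}).

\subsection{Computation of the transfer matrices}

Split the remaining copies into $2d+1$ families. At step $l<K$, use the family numbered $l$ modulo $2d+1$. Steps which use the same family read disjoint coordinates. Hence different steps use independent data.

Each matrix factor in (\ref{B_eq}) has the form $HG^+$, where $H$ is $G_l$, $G_{l+1}$ or $T_k$. In each case $H=H'A_W^*$ with $\|H'\|\le C\lambda_l^{1/2}$. Put $\Lambda=L\lambda_l$, and estimate $HG^+$ by
\begin{equation}\label{neumann_eq}
\frac{\widehat H}{\Lambda}\sum_{j=0}^{L^3-1}\ \prod_{t=1}^j\Big(\Id-\frac{\widehat G^{(t)}}\Lambda\Big),
\end{equation}
where $\widehat H,\widehat G^{(1)},\widehat G^{(2)},\dots$ come from $L^3$ different copies. By independence, the mean of (\ref{neumann_eq}) is
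\[
H'\big(\Id-(\Id-A_W^*A_W/\Lambda)^{L^3}\big)A_W^+.
\]
The spectrum of $A_W^*A_W/\Lambda$ lies in $[c/L,1]$. So this mean is within $Ce^{-cL^2}$ of $HG^+=H'A_W^+$, which has norm at most $C$.

The elementary factors in (\ref{neumann_eq}) have means of norm at most one, and variance at most $v=C\tau^2/\Lambda^2$. By (\ref{tau_eq}), $L^3Sv\to0$. Lemma \ref{prod_lem} and the triangle inequality in $L^2$ show that (\ref{neumann_eq}) has variance at most $eL^9v$. Note that $SL^9v\le C/L^2$.

Now define $\widehat B_{l,i}$ by (\ref{B_eq}), using $\widehat q_i$ and the estimates (\ref{neumann_eq}). It is a sum of a bounded number of products, each with at most $d$ factors. Divide the family into $d$ groups of $L^3$ copies, and take the $t$th factor of every product from the $t$th group. A second application of Lemma \ref{prod_lem}, after dividing the factors by a constant, gives
\begin{equation}\label{split_eq}
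\widehat B_{l,i}=B_{l,i}+D_{l,i}+N_{l,i},\qquad\|D_{l,i}\|\le C\lambda_K.
\end{equation}
Here $D_{l,i}$ is deterministic. The triples $(N_{l,i})_i$ are independent for different $l$, and $N_{l,i}$ has mean zero and variance at most
\begin{equation}\label{v_eq}
v_l=\frac{C\lambda_K^2}{\lambda_l^2KL^2}.
\end{equation}

\subsection{Proof of Theorem \ref{upper_thm}}

Starting from $\widehat A_0$, and discarding the earlier estimate of $A_1$, define
\[
\widehat A_{l+1}=\sum_i\widehat B_{l,i}\widehat A_lE_{l,i}^*\qquad(0\le l<K).
\]
The estimator $\widehat\phi$ has the components $\widehat A_0,\dots,\widehat A_K$ and no others. All the steps take polynomial time.

Put $\Delta_l=\widehat A_l-A_l$. We claim that
\begin{equation}\label{claim_eq}
\tn{\Delta_l}^2\le C\lambda_K/L\qquad(l\le K).
\end{equation}
We argue by induction. For $j<l$ we use only the weaker statement $\tn{\Delta_j}^2\le\lambda_j$, which follows from (\ref{claim_eq}) for large $n$. Thus $\tn{\widehat A_j}^2\le C\lambda_j$, and the constants do not grow with $l$.

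Set $b_0=\Delta_0$, $n_0=0$ and
\[
b_{j+1}=\sum_iD_{j,i}\widehat A_jE_{j,i}^*,\qquad n_{j+1}=\sum_iN_{j,i}\widehat A_jE_{j,i}^*.
\]
Theorem \ref{alg_thm} gives $\Delta_{j+1}=A_{j+1}\Phi_j(A_j^\flat\Delta_j)+b_{j+1}+n_{j+1}$. Since $A_j^\flat A_j=\Id$, iteration yields
\begin{equation}\label{duhamel_eq}
\Delta_l=b_l+n_l+\sum_{j<l}A_l\,\Phi_{l,j}\big(A_j^\flat(b_j+n_j)\big).
\end{equation}

First consider the bias terms. By (\ref{init_eq}) and (\ref{split_eq}), $\tn{b_j}\le C\lambda_K\lambda_j^{1/2}$. By (\ref{cond_eq}) and the first part of Theorem \ref{march_thm}, their total contribution to $\tn{\Delta_l}$ is at most $CK\lambda_K$. Its square is at most $C\lambda_K/K$, because $\lambda_K\le K^{-3}$.

Next consider the noise terms. The $n_j$ are martingale differences, so their contributions to (\ref{duhamel_eq}) are orthogonal in mean square. For a deterministic matrix $H$, (\ref{unit_eq}) gives
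\[
\E\langle n_{j+1},H\rangle^2\le3v_j\sum_i\E\|HE_{j,i}\widehat A_j^*\|_\HS^2\le3v_j\tn{\widehat A_j}^2\|H\|_\HS^2.
\]
The sequence $v_j$ increases. Hence $A_j^\flat n_j$ has variance at most $Cv_l$ for $j<l$, and $\tn{n_l}^2\le CSv_l\lambda_l$. By the second part of Theorem \ref{march_thm}, the squared contribution of all the noise terms is at most
\[
C\lambda_lv_l\Big(S+\sum_{j<l}\frac{2l+1}{2(l-j)+1}\Big)\le C\lambda_lv_lK\log K\le C\lambda_K/L,
\]
where we used (\ref{v_eq}). This proves (\ref{claim_eq}).

It follows that $\E\sum_{l\le K}\|\Delta_l\|_\HS^2\le CK^2\lambda_K/L$. So this sum is at most $K^{-2s-1}$ with probability tending to one.

The full error has three further parts. The first is the part of $1_{r\le R}F-F^K$ of degree at most $K$, which is exponentially small. The second is the part of $1_{r\le R}F$ of degree above $K$, whose squared $*$-norm is at most $CK^{-2s-1}$ by (R1). These parts and the $\Delta_l$ are supported in $r\le R$. The third is $1_{r>R}F$, whose squared $L^2$ norm is at most $CK^{-2s}$ by (R3). Since $R\asymp K$, (\ref{norm_eq}) gives
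\[
\dist(\widehat\phi,\phi)\le CK^{-s},\qquad\dist_*(\widehat\phi,\phi)\le CK^{-s-1/2}.
\]
Finally, $K\varepsilon\to\infty$, which absorbs the constants. The theorem is proved.

\section{Analysis of the information in an image}\label{lower_sec}

Let $K$ be a large power of two, and put $\mathcal G=\prod_{K\le l<2K}SO(V_l)$. For $O\in\mathcal G$, let $\phi_O$ be obtained from $\phi$ by replacing $A_l$ with $A_lO_l$ for $K\le l<2K$. This changes about $K^3$ parameters and preserves the first two moments of the images. We will show that a single image carries very little information about $O$.

Until the last paragraph of the section, $\phi$ is a fixed $\Gamma$-regular molecule and $O$ is Haar distributed. Constants depend on $\phi$ only through $\Gamma$.

In the Hilbert--Schmidt metric, $SO(m)$ has Ricci curvature $(m-2)/4$. So $\mathcal G$ has Ricci curvature at least $K/4$. The Bakry--\'Emery theorem \cite{Le,Me} gives
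\begin{equation}\label{BE_eq}
\Var f\le\frac4K\,\E|\nabla f|^2,\qquad\mathbb P(f-\E f\ge t)\le\exp\Big(-\frac{Kt^2}{8\,\mathrm{Lip}(f)^2}\Big).
\end{equation}
The first inequality extends, coordinate by coordinate, to functions with values in a Hilbert space.

The degree zero component contributes the same vector to every image, whatever $x$ and $O$ are. We subtract it, so that $I_x=I_x(\phi_O)$ has mean zero in $x$. Put
\[
z=\sum_Jz_J(\phi_O)\le\Gamma+z_K(\phi_O).
\]

\subsection{Isotypic decompositions}

As in \cite{HS}, the Peter--Weyl theorem gives $L^2(X;\mathbb C)=\bigoplus_{|m|\le l}\cH_{l,m}$. The space $\cH_{l,m}$ is irreducible of dimension $2l+1$ under spatial rotations, and has weight $m$ under rotations of the image plane. For a vector valued function $u$ on $X$, we write $u_{l,m}$ for its components.

For $y\in V_l$, write $y(x_\theta)=\sum_me^{im\theta}y^{(m)}(x)$, where $y^{(m)}\in\cH_{l,m}$. By Schur's lemma, $y\mapsto y^{(m)}$ is $\sqrt{w_{l,m}}$ times an isometry from the complexification of $V_l$ onto $\cH_{l,m}$, for some $w_{l,m}\ge0$. The Funk--Hecke formula gives $\int y(x_\theta)y(x_0)\,dx=P_l(\cos\theta)\|y\|^2$. Therefore, by a classical expansion \cite{Sz},
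\[
\sum_mw_{l,m}e^{im\theta}=P_l(\cos\theta)=\sum_{t=0}^lc_tc_{l-t}e^{i(l-2t)\theta},\qquad c_t=4^{-t}\binom{2t}t\le\frac1{\sqrt{1+t}}.
\]
It follows that
\begin{equation}\label{w_eq}
w_{l,m}\le\frac2{\sqrt{(1+l)(1+l-|m|)}},\qquad\|I_{l,m}\|^2=w_{l,m}\|A_l\|_\HS^2\quad(l\ge1).
\end{equation}

\begin{proposition}\label{tensor_prop}
Let $j\ge3$ and $\Psi(x)=I_x^{\otimes(j-1)}$. Then
\[
\sum_{K\le l<2K}\sum_mw_{l,m}\|\Psi_{l,m}\|^2\le C^jz^{2j-4}K^{-2s-2}\log K.
\]
\end{proposition}

For a proof, see Appendix \ref{proofs_sec}.

\subsection{Variation of the moments}

Put $\mu_j(O)=\int I_x^{\otimes j}dx$. Then $\mu_1=0$. The tensor $\mu_2$ has kernel $\sum_{l\ge1}P_l(\cos(\theta-\theta'))G_l$, so it does not depend on $O$.

Let $j\ge3$. The derivative of $\mu_j$ in the direction $O_lH$, with $H$ antisymmetric, is $j$ times the symmetrization of $\int\dot I_x\otimes\Psi(x)\,dx$. Here $\dot I_x$ is the image of the molecule whose only component is $A_lO_lH$. This expression is linear in $H$, and symmetrization is a contraction. To bound $|\nabla\mu_j|^2$ we may therefore omit the symmetrization and sum over an orthonormal basis of all of $\mathrm{End}(V_l)$.

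Take the basis $H=y_\alpha\otimes y_\nu$, where $(y_\nu)$ is an orthonormal basis of $V_l$. Then $\dot I_x(\theta)=y_\nu(x_\theta)A_lO_ly_\alpha$, and the sum over $\alpha,\nu$ equals
\[
\|A_l\|_\HS^2\sum_\nu\int\Big\|\int y_\nu(x_\theta)\Psi(x)\,dx\Big\|^2d\theta=\|A_l\|_\HS^2\sum_mw_{l,m}\|\Psi_{l,m}\|^2.
\]
By (R1), $\|A_l\|_\HS^2\le CK^{-2s-2}$. Proposition \ref{tensor_prop} and (\ref{BE_eq}) now give
\begin{equation}\label{varmu_eq}
\E_O\|\mu_j-\E_O\mu_j\|^2\le C^jK^{-4s-5}\log K\cdot\E_Oz^{2j-4}.
\end{equation}

\subsection{Computation of the information}

We pass from moments to divergences by the method of Bandeira, Rigollet and Weed \cite{BRW}. The law $\mathbb P_O$ of one image has, with respect to pure noise, the density
\[
\ell_O(Y)=\int\exp\Big(\frac{\langle Y,I_x\rangle}{\sigma^2}-\frac{\|I_x\|^2}{2\sigma^2}\Big)dx.
\]
Jensen's inequality, $\mu_1=0$ and (\ref{sup_eq}) give $\ell_O\ge c$. With $\E_0$ denoting expectation under pure noise,
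\[
\E_0\,\ell_O\ell_{O'}=\iint e^{\langle I_x(\phi_O),I_{x'}(\phi_{O'})\rangle/\sigma^2}dx\,dx'=\sum_j\frac{\langle\mu_j(O),\mu_j(O')\rangle}{j!\,\sigma^{2j}}.
\]
The Kullback--Leibler divergence is at most the $\chi^2$ divergence. Hence
\[
\mathrm{KL}(\mathbb P_O\|\mathbb P_{O'})\le C\,\E_0(\ell_O-\ell_{O'})^2=C\sum_{j\ge3}\frac{\|\mu_j(O)-\mu_j(O')\|^2}{j!\,\sigma^{2j}}.
\]
Let $\mathrm{Inf}(\phi)$ be the mutual information between $O$ and the $N$ images. It is at most $N$ times the average of this divergence over independent $O,O'$. Summing (\ref{varmu_eq}), and using $\sigma\ge\sigma_0$, we obtain
\begin{equation}\label{info_eq}
\mathrm{Inf}(\phi)\le CnK^{-4s-5}\log K\cdot\E_O\exp\big(Cz_K(\phi_O)^2\big).
\end{equation}

\subsection{Proof of Theorem \ref{lower_thm}}

Choose $K$ with $K^{4s+8}\asymp n\log^{3/2}n$, so that $K\varepsilon\to0$. Say that $\psi$ \emph{succeeds} if it satisfies one of the two inequalities of the theorem, with $\phi_O$ as the molecule. We first show that every fixed $\psi$ succeeds with probability at most $e^{-cK^3}$.

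Let $\mathcal P$ retain the part of a molecule with $K\le l<2K$ and $r\ge K/4$. It commutes with $O(3)$. The number $\alpha=\|\mathcal P\phi_O\|_*$ does not depend on $O$. By (\ref{taylor_eq}) with $S=K$, the part of $F$ with $l\ge K$ and $r<K/4$ is exponentially small. So (R2) gives $\alpha^2\ge cK^{-2s-1}$.

If $\psi$ succeeds, then (\ref{norm_eq}) gives $\|g\mathcal P\psi-\mathcal P\phi_O\|_*\le\alpha/4$ for some $g\in O(3)$. We may thus assume $\|\mathcal P\psi\|_*\le2\alpha$. The map $g\mapsto g\mathcal P\psi$ is then $CK\alpha$-Lipschitz, so its image has an $\alpha/4$-net of at most $CK^3$ points. Success implies that some point $u$ of the net is within $\alpha/2$ of $\mathcal P\phi_O$, and hence that
\[
\big\langle u/\|u\|_*,\mathcal P\phi_O\big\rangle_*\ge\alpha/2.
\]
As a function of $O$, the left side has mean zero and Lipschitz constant at most $\max_{l\ge K}\|A_l\|\le CK^{-s-3/2}$. By (\ref{BE_eq}) and a union bound, the probability of success is at most $e^{-cK^3}$.

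Fano's inequality now bounds the probability that any estimator succeeds by
\[
\frac{\mathrm{Inf}(\phi)+\log2}{cK^3}.
\]

Finally, let $\phi$ be random. For an orthonormal basis of harmonics, the vectors $Ay$ are independent and centered Gaussian, with a covariance which depends only on the degree (Section \ref{reg_sub}). So $\phi_O$ has the same law as $\phi$. By (\ref{info_eq}), the probability in the theorem is at most
\[
\mathbb P(\phi\text{ is not $\Gamma$-regular})+C_\Gamma\,nK^{-4s-8}\log K\cdot\E\exp(C_\Gamma z_K^2)+C_\Gamma K^{-3}.
\]
For fixed $\Gamma$, the last two terms tend to zero by the choice of $K$ and Proposition \ref{reg_prop}. The first tends to zero as $\Gamma\to\infty$. The theorem is proved.

\appendix

\section{Proofs}\label{proofs_sec}

\subsection{Proof of Theorem \ref{march_thm}}

Put $t=l-j$. Multiplication by $\omega_i$ raises the degree by at most one. Hence, up to a constant independent of the indices,
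\[
E_{l-1,i_t}\cdots E_{j,i_1}\,y=\Pi_l(\omega_{i_1}\cdots\omega_{i_t}\,y).
\]
These products define an equivariant linear map $(\R^3)^{\otimes t}\to\mathrm{Hom}(V_j,V_l)$. It depends only on the component in $V_t$ of the associated polynomial, since lower harmonics cannot raise the degree by $t$. It is nonzero by (\ref{unit_eq}). So the orthogonal complement of its kernel is irreducible of dimension $2t+1$, and by Schur's lemma the map is a multiple of an isometry there.

The sum which defines $\Phi_{l,j}$ does not depend on the orthonormal basis of $(\R^3)^{\otimes t}$. In a basis adapted to the kernel, we get
\[
\Phi_{l,j}(M)=\sum_{\alpha=1}^{2t+1}H_\alpha MH_\alpha^*,\qquad\sum_\alpha H_\alpha H_\alpha^*=\Id,\qquad\langle H_\alpha,H_\beta\rangle=\frac{2l+1}{2t+1}\,\delta_{\alpha\beta}.
\]
The last constant is found by taking the trace of the middle identity.

Let $y\in V_l$ be a unit vector and put $y_\alpha=H_\alpha^*y$, so that $\sum\|y_\alpha\|^2=1$. The middle identity gives $\|\sum H_\alpha My_\alpha\|^2\le\sum\|My_\alpha\|^2$. Taking expectations proves the first statement.

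The linear map $M\mapsto\sum H_\alpha My_\alpha$ has squared Hilbert--Schmidt norm
\[
\sum_{\alpha,\beta}\langle H_\alpha,H_\beta\rangle\langle y_\alpha,y_\beta\rangle=\frac{2l+1}{2t+1}.
\]
Applying it to a centered random vector with covariance at most $v\,\Id$ proves the second statement.

\subsection{Proof of Theorem \ref{alg_thm}}

We have $G=A_WA_W^*$ and $T_k=AM_kA_W^*$. Since $A_W^*G^+=A_W^+$,
\[
U_k=AM_kA_W^+,\qquad G_jG^+=A\Pi_jA_W^+\quad(|j-l|\le d).
\]
Injectivity gives $A_W^+A_W=\Id$. Thus $A_l^\flat A_l=\Id$, and $U_kAy=A(p_ky)$ for $y\in W_l$. A product of the $p_k$ of total degree at most $d$ maps $V_l$ into $W_l$. So the last identity can be applied to the factors of a monomial one after another, which gives $q(U)Ay=A(q(p)y)$ for $y\in V_l$. By (\ref{q_eq}),
\[
B_{l,i}=\gamma_lA\Pi_{l+1}\,\omega_i\,\Pi_lA_W^+=A_{l+1}E_{l,i}A_l^\flat.
\]
The formula for $A_{l+1}$ follows from (\ref{unit_eq}).

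\subsection{Proof of Proposition \ref{reg_prop}}\label{reg_sub}

\subsubsection{The covariance}

Let $j_l$ be the spherical Bessel function. For $y\in V_l$, the Funk--Hecke formula gives
\[
(Ay)(r)=\pm a(r)\int_\Ball j_l(r|v|)\,y(v/|v|)\,d\cW(v).
\]
Hence, for an orthonormal basis of harmonics, the vectors $Ay$ are independent and centered Gaussian. In degree $l$ their covariance is $\mathcal J_l\mathcal J_l^*$, where
\[
\mathcal J_l:L^2([0,1],4\pi t^2dt)\to\cR,\qquad\mathcal J_lf(r)=a(r)\int_0^1j_l(rt)f(t)\,4\pi t^2dt.
\]
For unit vectors $f$ and $y$, let $\nu_f$ be the probability distribution of $|\xi|$ under the squared Fourier transform of $f(|v|)y(v/|v|)$. By (\ref{norm_eq}), for every set of radii $\Omega$,
\begin{equation}\label{nu_eq}
\|1_\Omega\mathcal J_lf\|^2=\pi\int_\Omega\frac{a(r)^2}r\,d\nu_f(r).
\end{equation}

We claim that
\begin{equation}\label{J_eq}
\|\mathcal J_l\|^2\le C\lambda_l/(1+l),\qquad\|\mathcal J_l\|_\HS^2\le C\lambda_l.
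\end{equation}
For $0\le u\le(1+l)/4$ we have $|j_l(u)|\le u^l/(2l+1)!!\le(e/4)^l$. So the radii $r\le(1+l)/4$ contribute $O((e/4)^{2l})$ to both quantities. For larger radii, the first bound follows from (\ref{nu_eq}). The second follows from the estimate
\[
\int_0^1j_l(rt)^2t^2dt\le Cr^{-2},
\]
which is uniform in $l$. It is the case $y\in V_l$ of the trace inequality \cite{AH}
\[
\int_{|v|\le r}\Big|\int_\Sph e^{iv\cdot\omega}y(\omega)\,d\omega\Big|^2dv\le Cr\|y\|^2.
\]

We also need a lower bound. Let $M\ge1$. Consider the unit vectors $f$ for which $u(t)=tf(t)$ is supported in $[1/2,1]$ and lies there in the span of $\sin2\pi kt$, $1\le k\le M$. For these,
\[
\int r^2d\nu_f=4\pi\int\Big(u'^2+\frac{l(l+1)}{t^2}u^2\Big)dt\le(2\pi M)^2+4l(l+1).
\]
If $r_0\ge10(M+l)$, Markov's inequality gives $\nu_f([0,r_0])\ge1/2$. By (\ref{nu_eq}) and the min-max principle,
\begin{equation}\label{sing_eq}
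1_{r\le r_0}\mathcal J_l\ \text{ has $M$ singular values which are at least }\ cr_0^{-s-2}.
\end{equation}

\subsubsection{Conditions (R1) and (R2)}

Chevet's inequality \cite{V} gives
\[
\E\|A_l\|\le C\big(\|\mathcal J_l\|_\HS+\sqrt{2l+1}\,\|\mathcal J_l\|\big).
\]
Moreover, $\|A_l\|$ is a $\|\mathcal J_l\|$-Lipschitz function of the white noise. By (\ref{J_eq}) and Gaussian concentration, $\|A_l\|^2\le C\lambda_l$ outside an event of probability $e^{-l}$. The Borel--Cantelli lemma gives (R1). It also follows that $\|A|W_l\|\le C_1\lambda_l^{1/2}$ outside an event of probability $Ce^{-l}$.

Put $D_l=(2d+1)(2l+2d+1)\ge\dim W_l$, $M=2D_l$ and $r_0=10(M+l+d)$. Choose the integer $b$ so that $r_0\le b(1+l)$ for all $l$.

A unit vector $y\in W_l$ has squared norm at least $1/(2d+1)$ in one of the degrees. By (\ref{sing_eq}) and independence of the degrees, the covariance of $1_{r\le r_0}Ay$ has $M$ eigenvalues which are at least $c\lambda_l/M$. Since $\mathbb P(\chi^2_M\le tM)\le(et)^{M/2}$, we get
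\[
\mathbb P\big(\|1_{r\le r_0}Ay\|\le2\delta\lambda_l^{1/2}\big)\le(C\delta)^{2D_l}.
\]
The unit sphere of $W_l$ has a $\delta/C_1$-net of at most $(3C_1/\delta)^{D_l}$ points. Take $\delta$ to be a small constant. A union bound shows that $\|1_{r\le r_0}Ay\|\ge\delta\lambda_l^{1/2}$ for all unit vectors $y\in W_l$, outside an event of probability $Ce^{-l}$.

Almost surely, only finitely many $l$ are exceptional. For these, $1_{r\le r_0}A$ is still almost surely injective on $W_l$, because its columns are independent Gaussian vectors whose covariances have rank above $\dim W_l$. Enlarging $\Gamma$ gives (R2).

\subsubsection{Condition (R3)}

If a space of functions on a compact homogeneous space is invariant and has dimension $D$, then its elements satisfy
\begin{equation}\label{dim_eq}
\sup\|f\|^2\le D\int\|f\|^2.
\end{equation}
The same holds for vector valued functions with components in that space. Thus $\E\sup_\Sph p_k^2\le C(k+1)^2$, and $\sum_k(k+1)^{-4}\sup_\Sph p_k^2$ is almost surely finite.

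The integral of $F^2$ over $J\le|\xi|<2J$ is the squared norm of a Gaussian vector. Its covariance has trace at most $CJ^{-2s}$ and, by Plancherel's theorem, norm at most $CJ^{-2s-3}$. So the integral has variance at most $CJ^{-4s-3}$. Chebyshev's inequality and the Borel--Cantelli lemma along powers of two complete the proof of (R3).

\subsubsection{Condition (R4)}

The coefficients of $p_2,\dots,p_{13}$ have a joint density, since distinct monomials are linearly independent in $L^2(\Ball)$. Condition (R4) says that a matrix, polynomial in these coefficients, has full rank. So one example is enough. In coordinates $u,v,w$, take for $p_2,\dots,p_{13}$ the monomials
\[
u^2,\ u^3,\ v^4,\ v^5,\ w^6,\ w^7,\ u^7v,\ u^8w,\ v^9u,\ v^{10}w,\ w^{11}u,\ w^{12}v.
\]
Every pure power with exponent at least $30$ is a product of the first six.

In a monomial of degree $d$, choose a leading variable with exponent at least $d/3$. Consider another variable, with exponent $e$. If $e\ge30$, remove its pure power. If $e<30$, remove the $e$th power of the listed monomial which is linear in this variable and otherwise contains only the leading one. What remains is a power of the leading variable, with exponent at least $d/3-2\cdot12\cdot29\ge30$. So every monomial of degree $d$ is a product of listed ones.

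\subsubsection{Condition (R5)}

For fixed $x$, the vector $I_x^{[J]}$ is Gaussian, and $\E\|I_x^{[J]}\|^2\le C/J$ by (\ref{J_eq}). Let $p\ge24$ be even. The function $x\mapsto(I_x^{[J]})^{\otimes p/2}$ has degree less than $pJ$, so (\ref{dim_eq}) applies to it with $D\le C(pJ)^3$. Therefore
\[
\E z_J^p\le C(pJ)^3J^{p/4}(Cp/J)^{p/2}\le(CpJ^{-1/4})^{p/2}.
\]
Hence $\|z_J\|_{L^p}\le C\sqrt p\,J^{-1/8}$ for all $p\ge1$. Summing over $J$ gives (R5). Expanding the exponential gives the last assertion of the proposition.

\subsection{Proof of Proposition \ref{moment_prop}}

Let $\chi\in C_c^\infty(\R^2)$ equal one on the unit disc, and put $f(u)=\chi(u)(u_1\cos\theta+u_2\sin\theta)^k$. Let $\rho_{k,\theta}$ be the Hartley transform of $f$ divided by $a$. It decreases rapidly, so it belongs to $\cI$. The stochastic Fubini theorem and Hartley inversion give, for every $x$ and almost surely,
\[
\langle I_x,\rho_{k,\theta}\rangle=\int_\Ball f(v\cdot e_1,v\cdot e_2)\,d\cW(v)=p_k(x_\theta).
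\]
Both sides are trigonometric polynomials in $\theta$. This proves (1).

Let $x$ be Haar distributed, and let $(\theta,\theta')$ have density $\frac\pi2|\sin(\theta-\theta')|$. The law of $(x_\theta,x_{\theta'})$ is rotation invariant, and the inner product of the two vectors is uniform on $[-1,1]$. So they are independent and uniform on $\Sph$. The integral in (2) therefore equals
\[
\iint(2l+1)P_l(\omega\cdot\omega')\,p_k(\omega)F[\omega]\otimes F[\omega']\,d\omega\,d\omega'=AM_k\Pi_lA^*.
\]

For (3), use $\sin^2\theta\le|\sin\theta|$. The functions $(2l+1)P_l(\cos\theta)$ are orthogonal for the density $\frac\pi2|\sin\theta|$, with squared norms $2l+1$, and the bound follows.

\subsection{Proof of Lemma \ref{gauss_lem}}

Scale so that $\beta=1$, and put $m=\lfloor N/3\rfloor$. The covariance $\Sigma$ satisfies $0\le\Sigma\le\Id$, and $\E\|\eta_1-\mu\|^4\le D^2$.

Average $\frac12(\eta-\eta')^{\otimes2}$ over $m$ disjoint pairs of observations, and clip the eigenvalues to $[0,1]$. Clipping is the projection onto a convex set which contains $\Sigma$. So the result $\widehat\Sigma$ satisfies $\E\|\widehat\Sigma-\Sigma\|_\HS\le CD/\sqrt m$. The output is the average of $m$ other observations plus $\zeta/\sqrt m$, where $\zeta\sim\mathcal N(0,2\Id-\widehat\Sigma)$.

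We analyze it by Lindeberg's method. Assume $\mu=0$ and condition on $\widehat\Sigma$. For measurable $f:\R^D\to[0,1]$, put $g(u)=\E f(u+\zeta)$. The vector $\zeta$ contains an independent standard Gaussian summand. Gaussian integration by parts and the Wick isometry give $\|\nabla^kg\|_\HS\le\sqrt{k!}$. Also,
\[
\|\E\eta_1^{\otimes3}\|_\HS^2=\E\langle\eta_1,\eta_2\rangle^3\le\E\|\eta_2\|^3\le D^{3/2}.
\]
In $\E g(m^{-1/2}\sum\eta_i)$, replace the summands one at a time by $\mathcal N(0,\widehat\Sigma)$ vectors. Taylor's formula, with a remainder of order four, bounds the total change by
\[
C\big(\|\widehat\Sigma-\Sigma\|_\HS+D^{3/4}m^{-1/2}+D^2m^{-1}\big).
\]
After all the replacements we have the integral of $f$ against $\mathcal N(0,2\Id)$. Averaging over $\widehat\Sigma$ proves the lemma when $D\le\sqrt m$. Otherwise the bound is trivial.

\subsection{Proof of Lemma \ref{prod_lem}}

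The hypotheses give $\E H_jH_j^*\le(1+Sv)\Id$. By independence, $P=H_1\cdots H_{j-1}$ satisfies $\E PP^*\le e\,\Id$. Write
\[
H_1\cdots H_m-\E(H_1\cdots H_m)=\sum_jH_1\cdots H_{j-1}(H_j-\E H_j)\,\E H_{j+1}\cdots\E H_m.
\]
The terms are martingale differences. When paired with a matrix $H$, the $j$th term has variance at most $v\,\E\|P^*H\|_\HS^2\le ev\|H\|_\HS^2$. Summing over $j$ proves the lemma.

\subsection{Proof of Proposition \ref{tensor_prop}}

For an integer $T\ge0$, let $Q_T$ be the projection onto the sum of the $\cH_{l,m}$ with $l-|m|\le T$. Define the norm
\[
[u]=\sup_T(1+T)^{-1/4}\|Q_Tu\|.
\]
Multiplication by a function of degree less than $2J$ changes each of $l$ and $m$ by less than $2J$. Hence
\[
Q_T(u\otimes I^{[J]})=Q_T\big((Q_{T+4J}u)\otimes I^{[J]}\big),
\]
and so $[u\otimes I^{[J]}]\le(1+4J)^{1/4}\sup_x\|I_x^{[J]}\|\,[u]\le2z_J(\phi_O)[u]$.

For a power of two $J$, split $I=I^{<J}+I^{\ge J}$ according to degree. Summing the last inequality shows that tensoring, on either side, with $I$ or with $I^{<J}$ increases $[\,\cdot\,]$ by a factor of at most $2z$. On the other hand, (\ref{w_eq}) and (R1) give
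\[
\|Q_TI^{\ge J}\|^2\le C\sum_{l\ge J}l^{-2s-2}\,l^{-1/2}(1+T)^{1/2},\qquad\text{so}\qquad[I^{\ge J}]\le CJ^{-s-3/4}.
\]

Let $J$ be the largest power of two not exceeding $\max(1,K/j)$. The function $(I^{<J})^{\otimes(j-1)}$ has degree less than $K$; it is zero when $J=1$. So $\Psi$ and $\Psi'=\Psi-(I^{<J})^{\otimes(j-1)}$ have the same components for $l\ge K$.

By telescoping, $\Psi'$ is a sum of $j-1$ tensor products. Each has one factor $I^{\ge J}$ and $j-2$ factors equal to $I$ or $I^{<J}$. Since $J\ge K/2j$,
\[
[\Psi']\le C^jz^{j-2}K^{-s-3/4}.
\]
Finally, group the pairs $(l,m)$ according to the dyadic size of $1+l-|m|$. By (\ref{w_eq}), the sum in the proposition is at most
\[
CK^{-1/2}\sum_{T=1,2,4,\dots,2K}T^{-1/2}\|Q_T\Psi'\|^2\le CK^{-1/2}\log K\cdot[\Psi']^2.
\]
This is the required bound.

\subsection{Proof of Proposition \ref{class_prop}}

For $g\in O(3)$, the image of $g\psi$ in the frame $x$ is the image of $\psi$ in the frame $(g^{-1}e_1,g^{-1}e_2,\det g\cdot g^{-1}e_3)$. This change of frame preserves Haar measure and inner products of viewing directions. Thus $\nu_{g\psi}=\nu_\psi$, and we may assume that $\|\psi-\phi\|_*=\dist_*(\psi,\phi)$.

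The joint laws of $(x,x',Y,Y')$ under $\phi$ and under $\psi$ have Kullback--Leibler divergence $\|\psi-\phi\|_*^2/\sigma^2$. By Pinsker's inequality, their total variation distance is at most $\|\psi-\phi\|_*/(\sqrt2\sigma)$. The expected distance between the conditional laws is at most twice the distance between the joint laws. The proposition is proved.

\begin{thebibliography}{99}

\bibitem{AM} E. Abbe, L. Massouli\'e, A. Montanari, A. Sly and N. Srivastava, \emph{Group synchronization on grids}, Math. Stat. Learn. 1 (2018).

\bibitem{AH} S. Agmon and L. H\"ormander, \emph{Asymptotic properties of solutions of differential equations with simple characteristics}, J. Analyse Math. 30 (1976).

\bibitem{Ba} A. Balanov, T. Bendory, D. Edidin, J. Katz, S. Kreymer and N. Sharon, \emph{Provable method of moments for cryo-EM}, arXiv:2610.17892.

\bibitem{BB} A. S. Bandeira, B. Blum-Smith, J. Kileel, J. Niles-Weed, A. Perry and A. S. Wein, \emph{Estimation under group actions: recovering orbits from invariants}, arXiv:1712.10163.

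\bibitem{BRW} A. S. Bandeira, P. Rigollet and J. Weed, \emph{Optimal rates of estimation for multi-reference alignment}, arXiv:1702.08546.

\bibitem{BG} A. Barnett, L. Greengard, A. Pataki and M. Spivak, \emph{Rapid solution of the cryo-EM reconstruction problem by frequency marching}, arXiv:1610.00404.

\bibitem{BBS} T. Bendory, A. Bartesaghi and A. Singer, \emph{Single-particle cryo-electron microscopy: mathematical theory, computational challenges, and opportunities}, IEEE Signal Process. Mag. 37 (2020).

\bibitem{DFZ} Z. Dou, Z. Fan and H. Zhou, \emph{Rates of estimation for high-dimensional multi-reference alignment}, arXiv:2205.01847.

\bibitem{FL} Z. Fan, R. R. Lederman, Y. Sun, T. Wang and S. Xu, \emph{Maximum likelihood for high-noise group orbit estimation and single-particle cryo-EM}, arXiv:2107.01305.

\bibitem{GS} M. A. Gilles and A. Singer, \emph{A molecular prior distribution for Bayesian inference based on Wilson statistics}, arXiv:2202.09388.

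\bibitem{HS} R. Hadani and A. Singer, \emph{Representation theoretic patterns in three-dimensional cryo-electron microscopy II: the class averaging problem}, Found. Comput. Math. 11 (2011).

\bibitem{J} S. Janson, \emph{Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem{K} Z. Kam, \emph{The reconstruction of structure from electron micrographs of randomly oriented particles}, J. Theoret. Biol. 82 (1980).

\bibitem{Le} M. Ledoux, \emph{The Concentration of Measure Phenomenon}, American Mathematical Society, 2001.

\bibitem{LM} A. Liu and A. Moitra, \emph{Algorithms from invariants: smoothed analysis of orbit recovery over $SO(3)$}, arXiv:2106.02680.

\bibitem{Me} E. Meckes, \emph{The Random Matrix Theory of the Classical Compact Groups}, Cambridge University Press, 2019.

\bibitem{RBO} E. Romanov, T. Bendory and O. Ordentlich, \emph{Multi-reference alignment in high dimensions: sample complexity and phase transition}, SIAM J. Math. Data Sci. 3 (2021).

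\bibitem{RH} P. B. Rosenthal and R. Henderson, \emph{Optimal determination of particle orientation, absolute hand, and contrast loss in single-particle electron cryomicroscopy}, J. Mol. Biol. 333 (2003).

\bibitem{Si} A. Singer, \emph{Wilson statistics: derivation, generalization and applications to electron cryomicroscopy}, Acta Cryst. A 77 (2021).

\bibitem{SZSH} A. Singer, Z. Zhao, Y. Shkolnisky and R. Hadani, \emph{Viewing angle classification of cryo-electron microscopy images using eigenvectors}, SIAM J. Imaging Sci. 4 (2011).

\bibitem{SS} G. W. Stewart and J.-G. Sun, \emph{Matrix Perturbation Theory}, Academic Press, 1990.

\bibitem{Sz} G. Szeg\H{o}, \emph{Orthogonal Polynomials}, 4th ed., American Mathematical Society, 1975.

\bibitem{V} R. Vershynin, \emph{High-Dimensional Probability}, Cambridge University Press, 2018.

\end{thebibliography}

\end{document}
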